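\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,natbib,algorithm,algorithmic,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ep}{\epsilon}
\def\SPIDER{\textsc{Spider}}
\def\FLOOD{\textsc{Flood}}
\def\DESC{\textsc{Descend}}

\begin{document}
\title{\SPIDER\ Is Optimal in Dimension Seven:\\ Tight Complexity of Finding Stationary Points in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The optimality proofs for gradient descent, SGD and \SPIDER\ use functions whose dimension grows polynomially with the inverse accuracy $1/\ep$. We prove that the same lower bounds hold in constant dimension, for all randomized algorithms and with no logarithmic loss. In $\RR^7$, finding an $\ep$-stationary point of an average of $n=O(\ep^{-4})$ individually smooth functions takes $\Theta(n^{1/2}\ep^{-2})$ gradient evaluations. In $\RR^{17}$, the on-line problem takes $\Theta(\ep^{-3})$ evaluations, and $\Theta(\ep^{-4})$ are needed when gradients carry fresh additive Gaussian noise. We also determine the randomized complexity of finding a stationary point in the cube $[0,1]^d$, a problem posed by Vavasis in 1993, for every fixed $d\ge7$: it is $\Theta(\ep^{-2d/(d+4)})$. The upper bound comes from a new algorithm that improves the known exponent for every $d\ge3$. It also finds stationary points in $\RR^3$ with $O(\ep^{-3/2})$ queries, so gradient descent is not optimal there.
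\end{abstract}

\section{Introduction}

We look for an \emph{$\ep$-stationary point}, that is, a point with $\|\nabla f(x)\|\le\ep$, of a smooth non-convex objective
\begin{equation}\label{problem}
f(x)=\frac1n\sum_{i=1}^nf_i(x)\quad\text{(finite-sum)}\qquad\text{or}\qquad f(x)=\EE\,F(x;\zeta)\quad\text{(on-line)},\qquad x\in\RR^d .
\end{equation}
Four rates organize the theory of this problem. Gradient descent (GD) uses $O(\ep^{-2})$ exact gradients, and SGD uses $O(\ep^{-4})$ noisy ones. The \SPIDER\ method of \citet{spider} uses $O(n+n^{1/2}\ep^{-2})$ component gradients in the finite-sum case and $O(\ep^{-3})$ in the on-line case.

Each rate has a matching lower bound, but the hard instances spend at least one new dimension on every step of progress. For example, the lower bound of \citet{spider} lives in dimension $\tilde O(n^2\ep^{-4})$. Such results say nothing about a model of fixed size solved to increasing accuracy. The restriction is substantive, because GD can be beaten polynomially in the plane, and on the cube it can be beaten in every fixed dimension. This leaves a basic question: \emph{are the four rates optimal in any fixed dimension, and what is the right rate when they are not?}

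We show that all four rates are optimal once $d$ exceeds a small absolute constant. On the cube we find the exact exponent for every $d\ge7$.

\subsection{Related Works}

\paragraph{Variance reduction and high-dimensional lower bounds}
Recursive gradient estimators were introduced by \citet{sarah}. The rates above are due to \citet{spider} and, up to logarithms, to \citet{snvrg}; see also \citet{page}. The rate of SGD is from \citet{gl}. Matching lower bounds were proved by \citet{carmon} for exact oracles, by \citet{spider} and \citet{zhougu} for finite sums with averaged smoothness, and by \citet{arjevani} for the on-line case. Recently \citet{peng} extended the finite-sum bound to individually smooth components, and listed lower bounds in a fixed ambient dimension as an open direction.

\paragraph{Stationary points in fixed dimension}
\citet{vavasis} initiated this subject with an $O(\ep^{-2d/(d+2)})$ algorithm on $[0,1]^d$ and a deterministic $\Omega(\ep^{-1/2})$ lower bound on the square. \citet{bm} introduced gradient flow trapping, improved the exponent to $2(d-1)/(d+1)$, and extended the planar lower bound to randomized algorithms up to logarithms. \citet{hz} obtained $O(\ep^{-(d-1)/2})$ on the cube and $O(\ep^{-(d-1)})$ on $\RR^d$, and showed that the latter is tight for deterministic algorithms when $d=2$. \citet{chewi} treated $d=1$. We know of no lower bound in fixed dimension with a better exponent than the planar ones.

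\paragraph{Ideas that we borrow}
Hiding a random path, with one coordinate serving as a clock, is standard in discrete local search \citep{aldous,aaronson,zhang}. \citet{bm} used the unpredictable walks of \citet{bpp} for smooth functions. The first step of our algorithm is the random warm start of \citet{aldous}, and its confinement argument is in the spirit of gradient flow trapping. Spreading a secret weakly over all components of a finite sum is the dense weak hiding of \citet{peng}.

\subsection{Our Contributions}
\begin{enumerate}[(i)]
\item We prove that \SPIDER\ is optimal up to a universal constant for finite sums in every dimension $d\ge7$, even if each component is smooth (Theorem~\ref{thm:fs}). The case $n=1$ is the optimality of GD.
\item We prove that \SPIDER\ is optimal on-line for $d\ge17$, even with bounded noise and unlimited reuse of samples (Theorem~\ref{thm:online}). In dimension $17$, SGD is optimal under additive Gaussian noise (Theorem~\ref{thm:gauss}).
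\item We give an algorithm with cost $O(\ep^{-\min\{d/4,\,2d/(d+4)\}})$ on $[0,1]^d$ and $O(\ep^{-3/2})$ on $\RR^3$ (Theorem~\ref{thm:upper}). We prove a matching lower bound on the cube for all $d\ge7$ (Theorem~\ref{thm:cube}).
\end{enumerate}

\noindent\textbf{Organization.}
\S\ref{sec:idea} builds the hard function and states its key properties. \S\ref{sec:main} gives the lower bounds on $\RR^d$. \S\ref{sec:cube} treats the cube and low dimensions. \S\ref{sec:summary} lists what remains open. The appendix contains the proofs.

\medskip\noindent\textbf{Notation.}
Norms are Euclidean or spectral. A function is $L$-smooth if its gradient is $L$-Lipschitz. The letters $c,C$ denote positive constants that may change from line to line, and $\asymp$ means equality up to such constants. The \emph{germ} of a function at a point is its restriction to an arbitrarily small neighborhood. We write $H^2(\mu,\nu)=1-\int\sqrt{d\mu\,d\nu}$.

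We fix three smooth nondecreasing functions on $\RR$. The step $\beta$ equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. The ramp is $\Theta(v)=\int_{-\infty}^v\beta$. The profile $\psi$ is concave, with $\psi(v)=3v/2$ for $v\le1/2$ and $\psi(v)=1$ for $v\ge1$.

\section{Nested Rooms: Core Idea}\label{sec:idea}

Normalize the smoothness and the accuracy to be constants. We want a function with gap $T$ that costs $\Omega(T)$ queries. The obvious attempt digs a descending trench along a random path. Smoothness forces a trench of depth $T$ to have width $\sqrt T$, so it can be followed in $\sqrt T$ steps.

We instead let the trench run into a sequence of \emph{rooms}. A room is a thin, wide box whose floor slopes gently back toward its entrance. The trench leaves through the ceiling at a random place, and the next room lies far away in a random direction. On the floor of each room we dig a shallower, hence narrower, trench and repeat the construction. With $O(\log\log T)$ levels, no shortcut remains at any scale.

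\paragraph{Scales}
Write points as $X=(t,x)\in\RR\times\RR^{m+1}$, where $m=d-2\ge5$. We call $t$ the time. The first $m$ coordinates of $x$ are horizontal and the last is vertical. Fix $a\ge0$ such that
\begin{equation}\label{kappa}
\kappa:=\frac{2m}{d+2a}>\sqrt2 .
\end{equation}
Choose $\delta>0$ small in terms of $(d,a)$, and then a large constant $Q$. We write $y\ll z$ if $y/z\to0$ as $Q\to\infty$, uniformly in all other parameters.

Given a large $N$, put $\tilde q_J=N$, $\tilde q_{J-1}=N^{1/\kappa}$ and $\tilde q_j=\tilde q_{j+1}^{1/\sqrt2}$ for $1\le j\le J-2$, with $J$ chosen so that $Q\le\tilde q_1<Q^2$. Let $q_j$ be the power of two in $(\tilde q_j/2,\tilde q_j]$. Set $q_0=1$, $T=q_J$ and $M_j=q_j/q_{j-1}$. Let $\theta_j=q_j^{-\delta}$ for $0\le j\le J-2$ and $\theta_{J-1}=1$, so that $\sum_j\theta_j\le3$. For $j<J$ define, rounding up to integers,
\[
w_j=(q_{j+1}/\theta_j)^{1/2},\qquad \ell_j=\theta_jq_j,\qquad R_j=(w_j^{m+1+a}\theta_j^{-2})^{1/m},\qquad R_J=\ell_{J-1}M_J^{1/(m+1)} .
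\]
Let $K_j=[-R_j,R_j]^m\times[-w_j,w_j]$ for $1\le j<J$, let $K_J=[-R_J,R_J]^{m+1}$, and let $R=4\sqrt d\,R_J$.

\begin{lemma}\label{lem:scales}
For $1\le j<J$ we have $w_{j-1}\ll\theta_{j-1}w_j$, $\;w_j\ll R_j\ll\ell_j$, and
\begin{equation}\label{hide}
q_jw_j^a\Big[\Big(\frac{w_j}{R_j}\Big)^m+\Big(\frac{R_j}{\ell_j}\Big)^m\Big]\frac{w_j}{\ell_j}
+q_jw_{j-1}^a\Big(\frac{w_{j-1}}{R_j}\Big)^m\le C\theta_j .
\end{equation}
For $1\le j\le J-2$ we have $\ell_j\ll w_{j+1}$ and $(\ell_j/R_{j+1})^m\le C/M_{j+1}$. Finally, $\ell_{J-1}\ll R_J\ll T$ and $(\ell_{J-1}/R_J)^{m+1}\le1/M_J$.
\end{lemma}

\paragraph{The random path}
A level-$0$ \emph{block}, or \emph{leaf}, is a time interval of length $1$. For $1\le j<J$, a level-$j$ block consists of seven consecutive half-open phases:
\[
\text{travel, opening, children, approach, exit, closing, reset.}
\]
The children phase is a concatenation of $M_j$ blocks of level $j-1$. Each other phase has length $\ell_j$. A level-$j$ block thus contains $q_j$ leaves and has length at most $14q_j$. The single level-$J$ block $[0,S)$ has only a children phase, so $T\le S\le14T$.

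Each block of level $j\ge1$ has a center $c\in\RR^{m+1}$, which is $0$ at level $J$. If $1\le j<J$ and a level-$(j+1)$ block has center $c$, its $i$-th child has center $c+\mathrm{fold}(\xi_1+\dots+\xi_i)$. Here the $\xi_i$ are uniform on the integer points of $[-\ell_j,\ell_j]^{m+1}$, and $\mathrm{fold}$ maps $\RR^{m+1}$ onto $K_{j+1}$ by repeated reflection in the faces. Each block of level $1\le j<J$ also draws uniform integer points $b\in[-R_j,R_j]^m$ and $u\in[0,\ell_j/2]$. All draws are independent, and together they form the secret $\omega$, which takes finitely many values.

The smooth path $\gamma:\RR\to\RR^{m+1}$ starts at $0$ and moves only in three kinds of phases. Let $s\in[0,1)$ be the elapsed fraction of the phase, and $\gamma_{\rm old}$ the position at its start. In a level-$j$ block with center $c$,
\begin{align*}
\text{travel:}&\quad \gamma=(1-\beta(s))\gamma_{\rm old}+\beta(s)\,c,\\
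\text{approach:}&\quad \gamma=(1-\beta(s))\gamma_{\rm old}+\beta(s)\,(c+(b,0)),\\
\text{exit:}&\quad \gamma=c+\Big(b,\ w_j\,\Theta\big((\ell_j\beta(s)-u)/w_j\big)\Big).
\end{align*}

\paragraph{The function}
Consider a block of level $1\le j<J$ whose opening and closing start at times $t^o$ and $t^c$. During this block, put
\[
W_j(t,x)=1-\beta\Big(\frac{t-t^o-\|x-c\|}{w_j}\Big)\Big(1-\beta\Big(\frac{t-t^c}{\ell_j}\Big)\Big)\prod_{i=1}^{m+1}\beta\Big(4-\frac{|x_i-c_i|}{k_i}\Big),
\]
where $k_i$ are the half-widths of $K_j$. At all other times put $W_j=1$, and let $W_0=1$. The \emph{room} is $c+4K_j$, and $W_j=1$ outside it. Between opening and closing, $W_j$ does not depend on $t$ and vanishes on $c+3K_j$. For $0\le j<J$ let
\[
P_j(t,x)=\psi\big(\|x-\gamma(t)\|^2/w_j^2\big),\qquad B_j=P_jW_j .
\]

The heights $H_j(t)$ are not random. Let $H_0=0$ and $H_J(t)=T+2\Theta(t+R+1)-2\Theta(t-S-1)$. For $1\le j<J$, let $H_j=q_j$ outside the level-$j$ blocks. Inside one, $H_j'=2\beta(s)$ during travel and $H_j'=2$ from opening through closing. During reset, $H_j=q_j+(1-\beta(s))(\bar H-q_j)$, where $\bar H$ is the affine continuation of $H_j$. With $A_j=H_{j+1}-H_j$, the hard function is
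\begin{equation}\label{hard}
f(t,x)=-t+2\Theta(t-S)+E(t,x)+\sum_{j=0}^{J-1}A_j(t)B_j(t,x),
\end{equation}
where $E(t,x)=\Theta\big(\sqrt{1+\|x\|^2}-R\beta(1+t/R)\big)$. Only the $B_j$ depend on the secret.

\begin{proposition}[Landscape]\label{prop:land}
There is a constant $\eta>0$ such that the following hold for every $\omega$.
\begin{enumerate}[(i)]
\item For $i=0,1,2$, we have $\|\nabla^iB_j\|\le Cw_j^{-i}$ and $|A_j^{(i)}|\le C\theta_jw_j^{2-i}$. Moreover $f$ is $C$-smooth, $\|\nabla f\|\le C\sqrt T$, and $f(0)-\inf f\le CT$.
\item Every point with $\|\nabla f\|\le\eta$ lies in $\cZ=\{(t,x):S\le t\le S+1,\ \|x-\gamma(S)\|\le w_{J-1}\}$.
\end{enumerate}
\end{proposition}

Number the leaves $1,\dots,T$. Let $\cF_k$ be generated by the draws used to define $\gamma$ before leaf $k$. We predict the germ of $B_j$ at $X=(t,x)$ from $\cF_k$ as follows. If $t$ precedes the end of leaf $k$, use the true germ. Otherwise use $W_j$ if $t$ lies in the level-$j$ block containing leaf $k$, and use the constant $1$ if it does not. Let $Z_k(X)$ be the largest $w_j^a$ over the levels $j$ whose prediction is wrong, and $0$ if there are none.

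\begin{proposition}[Unpredictability]\label{prop:unpred}
For every $X$ there are deterministic numbers $\pi_k(X)$ with
\[
\EE[Z_k(X)\mid\cF_k]\le\pi_k(X),\qquad\sum_{k=1}^T\pi_k(X)\le C .
\]
Also, for $N$ large, $\Pr(X\in\cZ\mid\cF_k)\le2^{-10}$ for all $X$ and $k$.
\end{proposition}

Thus any one query is informative about a constant number of leaves in total. The next inequality turns this into a lower bound for exact and noisy oracles alike. A \emph{history} $h$ consists of the algorithm's random seed, its past queries and answers, and its current query.

\begin{proposition}[Information]\label{prop:info}
Let an algorithm make a bounded number of queries, whose answers have law $\mu(\cdot\mid\omega,h)$. Suppose that for each $k\le T$:
\begin{enumerate}[(a)]
\item there are laws $\nu_k(\cdot\mid\omega,h)$, which depend on $\omega$ only through $\cF_k$, such that for every fixed $h$ the prior of $\omega$ satisfies $\EE[H^2(\mu,\nu_k)\mid\cF_k]\le\lambda_k(h)$;
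\item every fixed output is correct with probability at most $2^{-10}$ given $\cF_k$.
\end{enumerate}
If the algorithm is correct with probability at least $1/2$, then $\EE\sum_{\rm queries}\sum_k\lambda_k(h)\ge T/2000$.
\end{proposition}

\section{Optimal Rates in Constant Dimension}\label{sec:main}

\subsection{Settings and Assumptions}

\begin{assumption}\label{ass:smooth}
We have $f(0)-\inf f\le\Delta$, and every component $f_i$ or $F(\cdot;\zeta)$ is $L$-smooth.
\end{assumption}

\begin{assumption}[On-line case]\label{ass:noise}
For all $x$ and $\zeta$, $\|\nabla F(x;\zeta)-\nabla f(x)\|\le\sigma$.
\end{assumption}

These are stronger than the mean-square assumptions under which \SPIDER\ is analyzed, which only strengthens the lower bounds.

\begin{definition}
A query names a point and a component, and returns the germ of that component at the point. In the on-line case the component may be a fresh sample or any earlier one. The \emph{complexity} of a class is the least number of queries with which a randomized algorithm outputs an $\ep$-stationary point with probability at least $1/2$ on every instance in the class.
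\end{definition}

A germ determines the value and all derivatives that exist. The matching algorithms in this section use gradients only.

\subsection{Lower Bounds}

In the three theorems below, $c>0$ is a universal constant.

\begin{theorem}[Finite-sum setting]\label{thm:fs}
Let $d\ge7$ and $1\le n\le cL^2\Delta^2\ep^{-4}$. Under Assumption~\ref{ass:smooth}, the complexity is at least $c\,n^{1/2}L\Delta\,\ep^{-2}$.
\end{theorem}

\begin{theorem}[On-line setting]\label{thm:online}
Let $d\ge17$ and $\ep\le c\min\{\sigma,L\Delta/\sigma\}$. Under Assumptions~\ref{ass:smooth} and~\ref{ass:noise}, the complexity is at least $c\,L\Delta\sigma\,\ep^{-3}$.
\end{theorem}

Theorems 1 and 2 of \citet{spider} give $O(L\Delta\sigma\ep^{-3}+\sigma^2\ep^{-2})$ and $O(n+n^{1/2}L\Delta\ep^{-2})$ for $\ep\le\sigma$. In the stated ranges these match our bounds in every parameter.

\begin{theorem}[Additive Gaussian noise]\label{thm:gauss}
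Let $d=17$ and $\ep^2\le cL\Delta$. Let $f$ be $L$-smooth with $f(0)-\inf f\le\Delta$. If each query returns only $\nabla f(x)+\zeta$ with a fresh $\zeta\sim N(0,\sigma^2I/d)$, the complexity is at least $c\,L\Delta\sigma^2\ep^{-4}$.
\end{theorem}

For $\sigma\ge\ep$ this matches SGD \citep{gl}. The sample functions $f(x)+\langle\zeta,x\rangle$ here are individually $L$-smooth. So smoothness of the samples does not by itself yield the rate $\ep^{-3}$: evaluating one sample at two points, as \SPIDER\ does, is essential.

\subsection{Comparison with Earlier Work}

Table~\ref{tab} summarizes the results, including those of \S\ref{sec:cube}. The earlier matching lower bounds for its first four rows need dimension polynomial in $1/\ep$.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Problem & Earlier upper bound & This work & Dimension\\ \hline
Exact oracle on $\RR^d$ & $\ep^{-2}$ (GD) & $\Theta(\ep^{-2})$ & $d\ge7$\\
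Finite-sum, $n=O(\ep^{-4})$ & $n^{1/2}\ep^{-2}$ (\SPIDER) & $\Theta(n^{1/2}\ep^{-2})$ & $d\ge7$\\
On-line & $\ep^{-3}$ (\SPIDER) & $\Theta(\ep^{-3})$ & $d\ge17$\\
Additive Gaussian noise & $\ep^{-4}$ (SGD) & $\Theta(\ep^{-4})$ & $d=17$\\ \hline
Exact oracle on $[0,1]^d$ & $\ep^{-2(d-1)/(d+1)}$ & $\Theta(\ep^{-2d/(d+4)})$ & $d\ge7$\\
Exact oracle on $[0,1]^d$ & $\ep^{-2(d-1)/(d+1)}$ & $O(\ep^{-2d/(d+4)})$ & $4\le d\le6$\\
Exact oracle on $[0,1]^3$ & $\ep^{-1}$ & $O(\ep^{-3/4})$ & $d=3$\\
Exact oracle on $\RR^3$ & $\ep^{-2}$ (GD) & $O(\ep^{-3/2})$ & $d=3$\\ \hline
\end{tabular}
\caption{Randomized query complexity in fixed dimension. The earlier bounds on the cube are from \citet{bm} and \citet{hz}.}\label{tab}
\end{table}

\section{Bounded Domains and Low Dimensions}\label{sec:cube}

In this section $n=1$ and constants may depend on $d$. On a box $K$, a point $x$ is \emph{$\ep$-stationary} if $\mathrm{dist}(-\nabla f(x),N_K(x))\le\ep$, where $N_K$ is the normal cone. This is the projected gradient criterion of \citet{bm}.

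Call $\Omega\subseteq K$ a \emph{trap for $x$} if $x\in\Omega$ and every connected subset of $\{p\in K:f(p)\le f(x)\}$ that meets $\Omega$ is contained in $\Omega$. The whole box is always a trap. Our algorithm uses a subroutine $\DESC(f,K,\Omega,x;u)$. Given a trap for $x$, it returns $x'\in\Omega$ with $f(x')\le f(x)$ such that either $x'$ is $\ep$-stationary or $f(x')\le f(x)-u$. Projected GD is one implementation, and a recursive call is another.

\begin{algorithm}[h]
\caption{\FLOOD: Input $L$-smooth $f$, box $K$, point $x$, trap $\Omega$ for $x$, depth $u$}\label{alg}
\begin{algorithmic}[1]
\STATE Split $K$ into congruent cells with sides at most $\sqrt{2u/(Ld)}$. Let $\mathcal G$ be the set of their corners.
\STATE Draw $\lceil|\mathcal G|^{1/2}\rceil$ uniform points of $\mathcal G$. Let $x_1$ minimize $f$ among $x$ and the drawn points in $\Omega$.
\STATE Let $x_2=\DESC(f,K,\Omega,x_1;2u)$. If $x_2$ is $\ep$-stationary, return it.
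\STATE Call $p\in\mathcal G\cap\Omega$ \emph{low} if $f(p)<f(x_1)$, and call a cell low if it has a low corner. Starting from a cell containing $x_2$, find all low cells reachable through touching low cells. Let $\Omega'$ be the intersection of their union with $\Omega$.
\STATE Let $x_3$ minimize $f$ among $x_2$ and the low corners of these cells.
\RETURN $\DESC(f,K,\Omega',x_3;2u)$
\end{algorithmic}
\end{algorithm}

Sampling leaves few low cells. The first descent goes deep enough that its whole basin is covered by low cells. The search then locates the bottom of that basin to within $u$, so the second descent must stop.

\begin{theorem}[Upper bounds]\label{thm:upper}
Using values and gradients, an $\ep$-stationary point of an $L$-smooth function can be found with expected number of queries
\begin{enumerate}[(i)]
\item $O\big(1+(L/\ep)^{\min\{d/4,\;2d/(d+4)\}}\big)$ on $[0,1]^d$;
\item $O\big(1+(L\Delta/\ep^2)^{\min\{d/4,\;1\}}\big)$ on $\RR^d$, if $f(0)-\inf f\le\Delta$.
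\end{enumerate}
\end{theorem}

\begin{theorem}[Lower bound on the cube]\label{thm:cube}
For every fixed $d\ge7$ and $\ep\le cL$, the complexity of $L$-smooth functions on $[0,1]^d$ is $\Theta\big((L/\ep)^{2d/(d+4)}\big)$.
\end{theorem}

Theorem~\ref{thm:upper}(ii) solves finite sums in $\RR^3$ at cost $O(n\ep^{-3/2})$, which beats \SPIDER\ when $n=o(1/\ep)$. Hence Theorem~\ref{thm:fs} is false for $d=3$.

\section{Summary and Future Directions}\label{sec:summary}

The rates of GD, SGD and \SPIDER\ are already forced by smooth landscapes of constant dimension, and the exponent on the cube is $2d/(d+4)$ for all $d\ge7$. We do not determine the exponents for $3\le d\le6$. The least dimension in which GD is optimal is one of $4,5,6,7$. We do not claim that $17$ is the smallest dimension for the stochastic results, and our constants are far from optimized. The deterministic complexity on the cube and the exact dependence on $n$ on bounded domains are not addressed here.

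\appendix
\section{Properties of the Hard Instance}

In the proofs of Lemma~\ref{lem:scales} and Proposition~\ref{prop:land}, constants do not depend on $Q$. Afterwards $Q$ is fixed and constants may depend on it. They never depend on $N$.

\subsection{Proof of Lemma~\ref{lem:scales}}
We have $q_{j+1}\asymp q_j^{\sqrt2}$ for $1\le j\le J-2$, and $q_J\asymp q_{J-1}^\kappa$ with $\sqrt2<\kappa<2$. We claim that
\[
w_j^{d+2a}\le C\theta_j^{m+4}q_j^m\qquad(1\le j<J).
\]
For $j=J-1$ this is the definition of $\kappa$. For smaller $j$ it holds for small $\delta$, because \eqref{kappa} says $\sqrt2(d+2a)/2<m$. Since $d+2a=m+2+2a$, the claim and the definition of $R_j$ give
\[
(R_j/\ell_j)^m\le C\theta_j^2w_j^{-1-a},\qquad(w_j/R_j)^m\le C\theta_j^2w_j^{-1-a}.
\]
This proves $w_j\ll R_j\ll\ell_j$ and bounds the first term of \eqref{hide}.

Next, $w_{j-1}\le Cq_j^{(1+\delta)/2}$ and $w_j\ge cq_j^{1/\sqrt2}$. These give $w_{j-1}\ll\theta_{j-1}w_j$. They also bound the second term of \eqref{hide}, because $1+(m+a)/2<(m+1+a)/\sqrt2$ for $m\ge5$.

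For $j\le J-2$ we have $w_{j+1}\ge q_{j+2}^{1/2}\ge cq_j$. Hence $\ell_j\ll w_{j+1}$ and $M_{j+1}\le Cw_{j+1}$, and so $R_{j+1}^m\ge w_{j+1}^{m+1}\ge cM_{j+1}\ell_j^m$. The statements about $R_J$ follow from its definition. \qed

\subsection{Proof of Proposition~\ref{prop:land}}

\paragraph{Containment}
Consider a level-$j$ block with center $c$. During its children and approach phases, Lemma~\ref{lem:scales} and induction on $j$ show that $\gamma\in c+\frac32K_j$, and that $B_i=1$ outside $c+2K_j$ for all $i<j$. Indeed, the children's centers lie in $c+K_j$, and everything belonging to a child stays within $C(\ell_{j-1}+w_{j-1})$ of its center. For $j<J$ the ball of radius $w_j$ around $\gamma$ is then in the interior of $c+3K_j$, where $W_j=0$. Therefore
\begin{equation}\label{contain}
B_j=W_j\text{ does not depend on $t$ during the children and approach phases.}
\end{equation}

\paragraph{Part (i)}
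In the phases of a level-$j$ block other than children, $\|\gamma'\|\le C$ and $\|\gamma''\|\le C/w_j$. So, at any time, either \eqref{contain} applies to $B_j$ or $\|\nabla^iP_j\|\le Cw_j^{-i}$ for $i\le2$. The function $W_j$ obeys the same bounds, except that during opening its Hessian is $O(w_j^{-2}+(rw_j)^{-1})$, where $r=\|x-c\|$. At those times $\gamma=c$ and $P_j\le2r^2/w_j^2$, which removes the singularity. This proves the bounds on $B_j$.

For $1\le j<J$ we have $q_j\le H_j\le30q_j$, $|H_j'|\le C/\theta_j$ and $|H_j''|\le C/(\theta_j^2q_j)$. Also $T\le H_J\le CT$ and $|H_J'|,|H_J''|\le C$. For small $\delta$ these give the bounds on $A_j$, and $A_j\ge\theta_jw_j^2/3$. Hence $\|\nabla^2(A_jB_j)\|\le C\theta_j$ and $\|\nabla(A_jB_j)\|\le Cw_j$. Summing over $j$ bounds the derivatives of $f$. Finally $f(0)=0$ and $f\ge-S-1$.

\paragraph{Part (ii)}
Let $r=\|x-\gamma(t)\|$. Write $\partial_r$ for the derivative in $x$ directed away from $\gamma(t)$, and put $\partial_*=\partial_t+\gamma'\cdot\nabla_x$, so that $\partial_*P_i=0$. The choice of $\psi$ gives
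\begin{equation}\label{profile}
\begin{aligned}
r^2\le w_i^2/2:&\qquad P_i=\tfrac32r^2/w_i^2,\qquad A_i\partial_rP_i\ge\theta_ir;\\
r^2\ge w_i^2/2:&\qquad P_i\ge\tfrac34,\qquad 1-P_i\le w_i\,\partial_rP_i .
\end{aligned}
\end{equation}
Suppose $\|\nabla f(t,x)\|\le\eta$. Then $|\partial_rf|\le\eta$ and $|\partial_*f|\le C\eta$. We derive a contradiction for small $\eta$ unless $(t,x)\in\cZ$.

First let $0\le t<S$, and let $j<J$ be the smallest level of a block containing $t$. Then $H_i'=2$ for $i>j$, while $H_i'=0$ and $W_i=1$ for $i<j$. For $i>j$, both $A_i'$ and $\partial_tB_i$ vanish. Also $\partial_tE=0$.

If $B_j(t,x)=1$, then all $B_i$ with $i\le j$ attain their maximum at $(t,x)$. Thus $\partial_tf=-1+H_{j+1}'=1$, a contradiction.

If $B_j(t,x)<1$, containment shows that $E$ and all $B_i$ with $i>j$ vanish nearby. Then
\begin{align}
\partial_*f&=-1+H_j'P_{j-1}+(2-H_j')B_j+A_jP_j\,\partial_*W_j,\label{dstar}\\
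\partial_rf&\ge A_{j-1}\partial_rP_{j-1}+A_j\partial_rB_j,\label{drad}
\end{align}
where terms with index $-1$ are omitted. There are three cases.

\emph{Case 1: $t$ is in a leaf, a travel or a reset.} Here $W_j=1$, so $A_j\partial_rP_j\le\eta$. If $r^2\le w_j^2/2$, then $r\le\eta/\theta_j$ by \eqref{profile}. Hence $P_j=O(\eta^2)$ and, for $j\ge1$, $|H_j'|P_{j-1}\le C\eta^2/(\theta_j^3q_j)=O(\eta^2)$. So $\partial_*f=-1+O(\eta)$. If $r^2\ge w_j^2/2$, then $P_{j-1}=1$ and $1-P_j\le3\eta/(\theta_jw_j)$. So $\partial_*f=1-(2-H_j')(1-P_j)=1+O(\eta)$, because $\theta_j^2w_j\ge1$.

In the remaining phases $H_j'=2$, and \eqref{dstar} reads $\partial_*f=-1+2P_{j-1}+A_jP_j\partial_*W_j$.

\emph{Case 2: one of these phases, and $r^2\le w_{j-1}^2/2$.} By Lemma~\ref{lem:scales},
\[
A_jP_j\|\nabla W_j\|\le Cr^2/w_j\le\theta_{j-1}r/2 .
\]
So \eqref{profile} and \eqref{drad} give $\theta_{j-1}r\le2\eta$. As $\theta_{j-1}w_{j-1}\ge1$, we get $P_{j-1}=O(\eta^2)$ and $\partial_*f=-1+O(\eta)$.

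\emph{Case 3: one of these phases, and $r^2\ge w_{j-1}^2/2$.} Now $\partial_*f\ge\frac12+A_jP_j\partial_*W_j$. During opening, $\gamma=c$ and $\partial_tW_j+\partial_rW_j\ge0$, so $\partial_*f+\partial_rf\ge\frac12$. During approach, exit and closing, $\partial_tW_j\ge0$. If $r>w_j$, this gives $\partial_tf=1+A_j\partial_tW_j\ge1$. If $r\le w_j$, we have $\partial_*W_j\ge0$, and hence $\partial_*f\ge\frac12$, for the following reasons. In approach, $W_j$ vanishes nearby. In closing, $\gamma'=0$. In exit, $\gamma$ moves vertically upward and $x$ is at height at least $-w_j$ relative to $c$, where $W_j$ is nondecreasing in the height.

Next let $t\ge S$. Here $\partial_tf=-1+2\beta(t-S)+H_J'P_{J-1}$. This is at least $1$ if $t\ge S+1$ or $r\ge w_{J-1}$, which leaves only $\cZ$.

Finally let $t<0$, so $r=\|x\|$. Put $e=\beta\big(\sqrt{1+r^2}-R\beta(1+t/R)\big)$. Then
\[
\partial_tf=-1+H_J'P_{J-1}-\beta'(1+t/R)\,e,\qquad\partial_rf\ge A_{J-1}\partial_rP_{J-1}+er/\sqrt{1+r^2}.
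\]
If $r\le1$, then $\partial_tf\le-\frac12$. If $r\ge1$, then $e\le2\eta$, which forces $t>-R$ and hence $H_J'=2$. By \eqref{profile}, $P_{J-1}$ is within $O(\eta)$ of $0$ or $1$. So $|\partial_tf|=1+O(\eta)$. \qed

\subsection{Proof of Proposition~\ref{prop:unpred}}
Fix $X=(t,x)$. Leaves that end after $t$ have $Z_k(X)=0$. For any other leaf $k$, let $j$ be the largest level below $J$ such that the level-$j$ block $I$ containing the leaf ends by time $t$. Let $I^+$ be the parent of $I$. Then $t\in I^+$, or $I^+$ is the top block and $t\ge S$. So $t$ and $j$ determine $I^+$, and at most $q_{j+1}$ leaves have a given $j$.

By \eqref{contain}, all levels above $j+1$ are predicted correctly. The leaves with $j=0$ therefore contribute at most $q_1w_1^a\le C$. We show that the leaves with a given $j\ge1$ contribute at most $C(\theta_j+\theta_{j+1})$, where $\theta_J:=0$. Summing over $j$ then proves the first assertion. All probabilities below are conditional on $\cF_k$.

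\emph{Case 1: $t$ is in the exit, closing or reset of $I^+$.} The draws $b,u$ of $I^+$ are independent of $\cF_k$. An error at a level $\le j$ requires $\|x-\gamma(t)\|\le w_j$. This confines $b$, and has probability at most $C(w_j/R_{j+1})^m$.

An error at level $j+1$ requires both that $\|x-\gamma(t)\|\le w_{j+1}$ and that $W_{j+1}$ does not vanish near $X$. Then $\gamma(t)$ is at least $2w_{j+1}$ above the center of $I^+$; after the exit phase this holds automatically. In that range $\Theta$ is affine, so the height of $\gamma(t)$ is a known number minus $u$. Both $b$ and $u$ are thus confined, and the probability is at most $C(w_{j+1}/R_{j+1})^m\,w_{j+1}/\ell_{j+1}$.

Multiply these two bounds by $q_{j+1}w_j^a$ and $q_{j+1}w_{j+1}^a$ respectively. By \eqref{hide}, the total is at most $C\theta_{j+1}$.

\emph{Case 2: $t$ is in a later child of $I^+$, or in its approach, or $t\ge S$.} Only levels $\le j$ can be wrong. Let $I'$ be the last child of $I^+$ that ends by time $t$. Suppose it comes $i\ge0$ places after $I$; at most $q_j$ leaves have a given $i$. Let $c'$ be its center, and write the position of $\gamma$ at its end as $c'+o$.

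The offset $o$ depends only on the draws $b,u$ of $I'$, which are independent of $\cF_k$ and of all centers in $I^+$. It lies in a given ball of radius $2w_j$ with probability at most $C(w_j/R_j)^mw_j/\ell_j$. By \eqref{hide}, this is at most $Cp_j$, where $p_j=\theta_j/(q_jw_j^a)$.

We also need a bound on $c'$. For $i\ge1$, each coordinate of a sum of $i$ steps has a unimodal law with atoms at most $C/(\ell_j\sqrt i)$. Under folding onto $[-\rho,\rho]$, the preimage of a point consists of at most two arithmetic progressions with difference $4\rho$. The folded coordinate therefore has atoms at most $C/(\ell_j\sqrt i)+C/\rho$. Apply this to the horizontal coordinates, or to all coordinates if $j+1=J$. By Lemma~\ref{lem:scales}, for every $y$ and $i\ge0$,
\begin{equation}\label{spread}
\Pr(\|c'-y\|\le C\ell_j)\le C\rho_i,\qquad\rho_i:=(i+1)^{-m/2}+1/M_{j+1}.
\end{equation}

Suppose that $t$ is in the next child, with center $c''$. An error requires $\|x-c'\|\le C\ell_j$. Condition on the walk up to $c'$.
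\begin{itemize}
\item If $t$ is in the travel phase and $\beta(s)\le\frac12$, condition also on $c''$. An error confines $o$ to a ball of radius $2w_j$, which has probability at most $Cp_j$.
\item Otherwise, condition on $o$ and on the draws inside the next child. An error requires $x\in c''+4K_j$ or $\|x-\gamma(t)\|\le w_j$. Either event confines $c''$ to a translate of $4K_j$. This has probability at most $C(R_j/\ell_j)^mw_j/\ell_j\le Cp_j$, by \eqref{hide}.
\end{itemize}
With \eqref{spread}, the error probability is at most $C\rho_ip_j$.

Suppose instead that $t\ge S$, or that $t$ is in the approach of $I^+$ with $\beta(s)\le\frac12$. In the latter case condition on the target of the approach. An error confines $c'+o$ to a ball of radius $2w_j$, which again has probability at most $C\rho_ip_j$.

These bounds contribute $q_jw_j^a\sum_{i<M_{j+1}}C\rho_ip_j\le C\theta_j$. It remains to treat the approach with $\beta(s)>\frac12$. There an error confines the draw $b$ of $I^+$ to a ball of radius $2w_j$. This contributes $Cq_{j+1}w_j^a(w_j/R_{j+1})^m\le C\theta_{j+1}$.

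For the last assertion, $X\in\cZ$ confines the draw $b$ of the last level-$(J-1)$ block, which is independent of every $\cF_k$. The probability is at most $C(w_{J-1}/R_{J-1})^m$, which tends to $0$ as $N\to\infty$. \qed

\subsection{Proof of Proposition~\ref{prop:info}}
Fix $k$. Let $p_s$ and $q_s$ be the densities, given $\omega$, of the transcript after $s$ answers under $\mu$ and under $\nu_k$. Let $\bar p_s=\EE[p_s\mid\cF_k]$, where the average is over the prior with the transcript held fixed. Both $q_s$ and $\bar p_s$ depend on $\omega$ only through $\cF_k$. Let $\tau$ be the first $s$ at which $p_s>16q_s$, or $q_s>8\bar p_s$, or the algorithm halts. Let $\mathsf P$ and $\mathsf Q$ be the joint laws of $\omega$ and the stopped transcript under $\mu$ and $\nu_k$.

In the real interaction, $q_s/\bar p_s$ is a nonnegative supermartingale started at $1$, with respect to $\cF_k$ and the transcript. So it ever exceeds $8$ with probability at most $1/8$. If neither inequality ever holds, then $p_s\le128\bar p_s$ when the algorithm halts. By (b), this happens together with a correct output with probability at most $128\cdot2^{-10}=1/8$.

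Consequently the event $\{p_\tau>16q_\tau\}$ has $\mathsf P$-probability at least $1/4$. Its $\mathsf Q$-probability is at most $1/16$. Hence $H^2(\mathsf P,\mathsf Q)\ge\frac12(3/16)^2$.

On the other hand, telescoping the Hellinger affinity gives
\[
H^2(\mathsf P,\mathsf Q)=\sum_s\EE_\omega\int\mathbf 1_{\{s<\tau\}}\sqrt{p_sq_s}\;H^2\big(\mu(\cdot\mid\omega,h),\nu_k(\cdot\mid\omega,h)\big),
\]
where the integral is over transcripts of length $s$ and $h$ is the resulting history. For $s<\tau$ we have $\sqrt{p_sq_s}\le4q_s\le32\bar p_s$. Use this bound, keep only the condition that the algorithm has not halted, and apply (a). The right side is then at most $32\,\EE\sum_{\rm queries}\lambda_k(h)$, under the real law. So this expectation is at least $1/2000$. Sum over $k$. \qed

\section{Proofs of the Main Theorems}

\subsection{Proof of Theorems~\ref{thm:fs} and~\ref{thm:online}}
Take $(d,a)=(7,0.02)$ for Theorem~\ref{thm:fs} and $(d,a)=(17,2.02)$ for Theorem~\ref{thm:online}. Both satisfy \eqref{kappa}. Higher dimensions follow by adding coordinates on which nothing depends. We encode each $B_j$ by locally determined bits, and then spread each bit over the $n$ components.

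\paragraph{Step 1: encoding by bits}
Let $\phi$ be the centered tensor-product cubic B-spline, and let $\Pi_hg(X)=\sum_{p\in\mathbb Z^d}g(hp)\phi(X/h-p)$. We use two elementary facts.

First, $\phi$ is $C^2$ with compact support, and $\Pi_h$ reproduces affine functions. By Taylor's formula, $\|\nabla^i(\Pi_hg-g)\|\le Ch^{2-i}\sup\|\nabla^2g\|$ for $i\le2$.

Second, the refinement identity with one-dimensional mask $(1,4,6,4,1)/8$ writes $\Pi_{2h}g$ as a spline of mesh $h$. Its coefficient at $p$ is a convex combination of values of $g$ at $O(1)$ points within $Ch$ of $hp$, and these points have barycenter $hp$. So the coefficients of $\Pi_hg-\Pi_{2h}g$ are at most $Ch^2\sup\|\nabla^2g\|$.

Fix $j$, write $w=w_j$, and let $h_l=2^l\varsigma/w$ for a small constant $\varsigma$. Telescope from $l=0$ to the first $l$ with $h_l\ge w$. This gives
\[
\Pi_{h_0}B_j=\sum_{l,p}\alpha_{l,p}\,\phi(X/h_l-p),\qquad|\alpha_{l,p}|\le C_0(h_l/w)^2 .
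\]
Each $\alpha_{l,p}$ is determined by the values of $B_j$ at $O(1)$ fixed points. Round it to
\[
C_0(h_l/w)^2\Big(-1+\sum_{v=0}^{V}2^{-v}\,b_{l,p,v}\Big),\qquad b_{l,p,v}\in\{0,1\},\quad V=O(\log(w/\varsigma)),
\]
and call the resulting spline $\tilde B_j$. We choose $V$ so that $\tilde B_j-B_j$ and its gradient are at most $C\varsigma w^{-3}$, and $\|\nabla^2\tilde B_j\|\le Cw^{-2}$.

Define $\tilde f$ by \eqref{hard} with $\tilde B_j$ in place of $B_j$. Fix $\varsigma$ so small that $\|\nabla\tilde f-\nabla f\|\le C\varsigma\sum_jw_j^{-1}\le\eta/2$. Then $\tilde f$ is $C$-smooth, has gap at most $CT$, and all its $\eta/2$-stationary points lie in $\cZ$.

Its germ at any point involves $O(\log^2w_j)$ bits of level $j$. Predict a level-$j$ bit $b$ by the bit $\hat b_k$ computed from the predicted values of $B_j$. Proposition~\ref{prop:unpred} gives deterministic bounds on $\Pr(b\ne\hat b_k\mid\cF_k)$ whose sum over $k$ is at most $Cw_j^{-a}$.

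\paragraph{Step 2: the components}
Let $\vartheta_j=w_j^{a/2-0.005}/\sqrt n$, so that $\vartheta_j\ge n^{-1/2}$. If $\vartheta_j>1/10$, every component uses the true level-$j$ bits.

Otherwise $n\ge100$. Put $n_0=\lfloor n/2\rfloor$ and $n_1=\lceil\vartheta_jn\rceil$. For each level-$j$ bit $b$, independently draw a uniform array $z\in\{0,1\}^n$ with exactly $n_0+bn_1$ ones. In the $i$-th component $f_i$, replace $b$ by $(nz_i-n_0)/n_1$. These replacements average to $b$ exactly, so $\frac1n\sum_if_i=\tilde f$.

Each replacement differs from $b$ by at most $2/\vartheta_j$. Summing over $l$ and $v$, the change in $\tilde B_j$ has value, gradient and Hessian at most $C/\vartheta_j$, $C/(\vartheta_jw_j)$ and $C\log w_j/(\vartheta_jw_j^2)$. Therefore
\[
\|\nabla^2(f_i-\tilde f)\|\le C\sum_j\frac{\log w_j}{\vartheta_j}\le C\sqrt n,\qquad
\|\nabla(f_i-\tilde f)\|\le C\sum_j\frac{w_j}{\vartheta_j}.
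\]
The last sum is at most $C\sqrt n$ when $a=2.02$.

\paragraph{Step 3: the cost of a query}
A query to $f_i$ can be simulated by reading entry $i$ of $O(\log^2w_j)$ arrays at each level $j$, or the bits themselves at levels without arrays. We strengthen the oracle: as soon as $n/8$ distinct entries of an array have been read, it reveals the bit. Later reads of that array, and repeated reads, then have a law determined by the history, and cost nothing in Proposition~\ref{prop:info}. For all other reads and reveals, let $\nu_k$ be the law obtained with $\hat b_k$ in place of $b$.

Suppose $s<n/8$ entries have been read, of which $s'$ were ones. The next entry is $1$ with probability $(n_0+bn_1-s')/(n-s)\in[1/3,4/5]$. Changing $b$ changes this by at most $C\vartheta_j$, so $H^2\le C\vartheta_j^2\mathbf 1\{b\ne\hat b_k\}$. Thus a read has $\sum_k\lambda_k\le C\vartheta_j^2w_j^{-a}$.

A reveal has $\sum_k\lambda_k\le Cw_j^{-a}$. We charge it to the $n/8$ reads that preceded it. At a level without arrays we use $1\le100\vartheta_j^2$ instead. The amortized total for one query is at most
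\[
C\sum_j\vartheta_j^2w_j^{-a}\log^2w_j=\frac Cn\sum_jw_j^{-0.01}\log^2w_j\le\frac Cn .
\]
Call an output correct if it lies in $\cZ$. By Propositions~\ref{prop:unpred} and~\ref{prop:info}, finding an $\eta/2$-stationary point with probability $1/2$ on this random instance takes at least $cnT$ queries.

\paragraph{Step 4: scaling}
Replace $f_i(X)$ by $(2\ep\mu/\eta)f_i(X/\mu)$ with $\mu=C\sqrt n\,\ep/L$. The components become $L$-smooth, and $\eta/2$-stationarity becomes $\ep$-stationarity. The gap is at most $CT\sqrt n\,\ep^2/L$. So we may take $T\asymp N=cL\Delta/(\sqrt n\,\ep^2)$, which is large under the hypothesis on $n$. This proves Theorem~\ref{thm:fs}.

For Theorem~\ref{thm:online}, let $\zeta$ be uniform on $\{1,\dots,n\}$, with $n=\lfloor c'\sigma^2/\ep^2\rfloor\ge1$ for a small constant $c'$. The gradient noise is at most $C\sqrt n\,\ep\le\sigma$, and $N\asymp L\Delta/(\sigma\ep)$ is large. An on-line algorithm is a special case of a finite-sum algorithm. It therefore needs $cnT\asymp L\Delta\sigma\ep^{-3}$ queries. \qed

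\subsection{Proof of Theorem~\ref{thm:gauss}}
Use $f$ from \eqref{hard} with $(d,a)=(17,2.02)$, scaled as in Step 4 with $n=1$. Then $T\asymp L\Delta/\ep^2$, and in the original units the noise has variance $s^2\asymp\sigma^2/\ep^2$ per coordinate.

Let $\nu_k$ be the Gaussian centered at the gradient computed from the predicted germs. A wrong level $j$ changes this gradient by at most $Cw_j$, and the $w_j$ grow at least geometrically. Since $a\ge2$, the squared total change is at most $CZ_k(X)$. Hence $H^2\le CZ_k(X)/s^2$. Propositions~\ref{prop:unpred} and~\ref{prop:info} give the lower bound $cTs^2\asymp L\Delta\sigma^2\ep^{-4}$. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}
Let $\mathsf A(D)$ be the expected cost of finding, in a given trap, an $\ep$-stationary point with value at most $f(x)$, on boxes with sides at most $D\ep/L$. Let $\mathsf P(U)$ be the expected cost of \DESC\ with $u=U\ep^2/L$. Membership in our traps can be tested without new queries.

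\paragraph{Analysis of \FLOOD}
Let $v=f(x_1)$. The expected number of low grid points is at most $|\mathcal G|^{1/2}$, because $x_1$ is at least as good as the best of $\lceil|\mathcal G|^{1/2}\rceil$ uniform draws. Line 4 spends $O(1)$ queries per low point. If line 3 does not return, then $f(x_2)\le v-2u$.

Let $p\in\Omega$ satisfy $f(p)\le v-2u$, and take any cell containing $p$. Choose a corner $p'$ with $\langle\nabla f(p),p'-p\rangle\le0$. By smoothness, $f\le f(p)+u<v$ on the segment from $p$ to $p'$. Since $\Omega$ is a trap, $p'\in\Omega$. Thus
\begin{equation}\label{corner}
\text{every cell containing $p$ has a low corner $p'$ with $f(p')\le f(p)+u$.}
\end{equation}

Now take a connected subset of $\{f\le v-2u\}$ that meets $\Omega'$. It lies in $\Omega$. By \eqref{corner}, all cells that meet it are low, and these cells form a connected family. So it lies in $\Omega'$, and $\Omega'$ is a trap for $x_3$.

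By \eqref{corner} again, no point of $\Omega'$ has value below $f(x_3)-u$. The last call to \DESC\ must therefore return an $\ep$-stationary point. For every $U>0$ we have shown
\begin{equation}\label{rec}
\mathsf A(D)\le C(1+D^2/U)^{d/4}+2\,\mathsf P(2U).
\end{equation}

\paragraph{Two implementations of \DESC}
Let $x^+$ be the projection of $x-\nabla f(x)/L$ onto $K$. On the segment from $x$ to $x^+$ we have $f\le f(x)$, so $x^+$ stays in the trap. Moreover $f(x^+)\le f(x)-\frac L2\|x^+-x\|^2$, and $x^+$ is $2L\|x^+-x\|$-stationary. Hence projected GD gives $\mathsf P(U)\le8U+2$.

Alternatively, put $\rho=\ep/L$ and
\[
g(p)=f(p)+\frac\ep2\Big(\sqrt{\rho^2+\|p-x\|^2}-\rho\Big),\qquad K'=\{p\in K:\|p-x\|_\infty\le2u/\ep+\rho\}.
\]
Then $g$ is $\frac32L$-smooth, $g\ge f$ and $g(x)=f(x)$. In particular $\Omega\cap K'$ is a trap for $x$ with respect to $g$. Find in it an $\ep/2$-stationary point $x'$ of $g$ on $K'$ with $g(x')\le g(x)$. If $\|x'-x\|_\infty<2u/\ep+\rho$, the normal cones of $K$ and $K'$ at $x'$ agree, so $x'$ is $\ep$-stationary for $f$ on $K$. Otherwise $f(x')\le f(x)-u$. Hence $\mathsf P(U)\le\mathsf A(12U+6)$. Both implementations also work for $K=\RR^d$.

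\paragraph{Conclusion}
Using GD and $U=D^{2d/(d+4)}$ in \eqref{rec} gives $\mathsf A(D)=O(1+D^{2d/(d+4)})$. Using recursion and $U=D/1000$ gives, for $D\ge1000$,
\[
\mathsf A(D)\le CD^{d/4}+2\,\mathsf A(0.03D).
\]
Since $2\cdot0.03^{1/4}<1$, this yields $\mathsf A(D)=O(1+D^{d/4})$. Part (i) follows with $D=L/\ep$. Part (ii) is one call to \DESC\ on $\RR^d$ with $u=2\Delta$. \qed

\subsection{Proof of Theorem~\ref{thm:cube}}
The upper bound follows from Theorem~\ref{thm:upper} and Markov's inequality. For the lower bound take $a=0$, which satisfies \eqref{kappa} for all $d\ge7$. Then $q_{J-1}^m\asymp T^{d/2}$, so
\[
R^{d-1}\asymp M_Jq_{J-1}^{m+1}\asymp T^{1+d/2},\qquad\sqrt T\le R\le T .
\]
The secret part of $f$ lies in a cylinder of length $O(T)$ and radius $R/2$. We coil this cylinder into a cube of comparable volume, and then fill the rest of the cube without creating stationary points. Write points of the cube as $Y=(Y_1,Y')$, and call $Y_1$ the altitude.

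\paragraph{The coil}
Let $k=\lceil(T/R)^{1/d}\rceil$. Consider the lattice path in $\mathbb Z\times\{0,\dots,k-1\}^{d-1}$ that comes up the first axis to altitude $1$. It then repeatedly traverses a Hamiltonian path of its current layer and steps up to the next layer. Round its corners with one fixed smooth monotone template, so that the altitude remains nondecreasing.

Add $k^{1-d}$ times the arc length to the altitude. This can only increase distances between points of the curve. The result has bounded derivatives, and parameters at distance $s$ are mapped to points at distance at least $c\min(s,1)$. It therefore has an embedded normal tube of some fixed radius.

Dilate by a large multiple of $R$ and parametrize by arc length. We obtain a curve $\Gamma$ with $\Gamma(t)=(t,0)$ for $t\le10R$, with transversal extent $O(kR)$, and with
\[
\Gamma_1'\ge ck^{1-d},\qquad\Gamma_1(t)\le C(R+tk^{1-d})\quad(t\ge0).
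\]
Let $e_1(t),\dots,e_{d-1}(t)$ be a parallel normal frame, and put $\Phi(t,x)=\Gamma(t)+\sum_ix_ie_i(t)$ for $\|x\|\le3R$. This map is injective and is the identity for $t\le10R$. The first derivatives of $\Phi$ and $\Phi^{-1}$ are $O(1)$, and the second derivatives are $O(1/R)$. Also $\partial_t\Phi$ is a multiple of $\Gamma'(t)$ by a factor in $[\frac12,\frac32]$.

Choose $D=CkR$ so large that the tube avoids the side faces of $[-D,D]^d$ and meets its top face only at times $t\ge S+1$. Then
\[
D\asymp(TR^{d-1})^{1/d}\asymp T^{(d+4)/(2d)} .
\]

\paragraph{The function on the cube}
For $\Lambda=Ck^{d-1}$ and $Y_1\ge0$, define the background
\[
G(Y)=Y_1+H_J(0)+E(0,Y')+\Lambda R\,\Theta(Y_1/R-1).
\]
Put $F=f$ where $Y_1\le R$. Where $Y_1\ge0$, put $F=G$ outside $\Phi(\{\|x\|\le2R\})$, and inside it put
\[
F\circ\Phi=(1-\chi)f+\chi\,G\circ\Phi,\qquad\chi=\beta(\|x\|/R-1).
\]
The two definitions agree on $0\le Y_1\le R$, because $G=f$ there when $\|Y'\|\ge R$.

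On the part of the tube with $t\ge0$ inside the cube, we have $t\le CT$. So there $|f|,|G|\le CT\le CR^2$. The gradients of $f$ and $G$ are $O(R)$, since $\Lambda\le CT/R$, and their Hessians are $O(1)$. Hence $F$ is $C$-smooth on the cube.

\paragraph{No new stationary points}
Outside the tube, where $Y_1\ge0$, we have $\partial_{Y_1}F\ge1$. In the core $\|x\|\le R$ we have $\|\nabla F\|\asymp\|\nabla f\|$, and Proposition~\ref{prop:land} applies. It also applies where $Y_1\le R$.

In the shell $R\le\|x\|\le2R$ with $t\ge0$, we have $\partial_tf\ge1$. There we also have $\langle\nabla G,\Gamma'\rangle\ge1$. This is immediate for $t\le10R$. For larger $t$ we have $Y_1\ge2R$, and the inner product is at least $\Lambda\Gamma_1'-1\ge1$ by the choice of $\Lambda$. Since $\chi$ does not depend on $t$, it follows that $\partial_t(F\circ\Phi)\ge\frac12$ in the shell.

At each boundary point there is a feasible direction of descent with slope at least a constant:
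\begin{itemize}
\item on the bottom face, increase $Y_1$, since $\partial_tf=-1$ there;
\item on a side face with $Y_1\le0$, move toward the axis, since $\partial_rf\ge\frac12$ there;
\item outside the tube with $Y_1>0$, decrease $Y_1$;
\item in the tube on the top face, use $-\partial_t\Phi$, since $t\ge S+1$ and so $\partial_t(F\circ\Phi)\ge\frac12$.
\end{itemize}
Thus, for some constant $\eta'>0$, all $\eta'$-stationary points of $F$ on the cube lie in $\Phi(\cZ)$.

\paragraph{Conclusion}
The germ of $F$ at a point is either independent of $\omega$ or determined by the germ of $f$ at one known point $X$. Let $\nu_k$ be the answer computed from the predicted germs. Since $a=0$, we have $H^2\le Z_k(X)$. Propositions~\ref{prop:unpred} and~\ref{prop:info} show that $cT\asymp D^{2d/(d+4)}$ queries are necessary.

Finally, rescale $[-D,D]^d$ to $[0,1]^d$ and multiply $F$ by $cL/D^2$. The function becomes $L$-smooth, and the threshold $\eta'$ becomes $c'L/D$. Choosing $N$ so that $D$ is a small constant multiple of $L/\ep$ completes the proof. \qed

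\end{document}
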